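\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Spectral gaps of Wigner matrices as rare selection outcomes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
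An interval that usually contains many eigenvalues of a random matrix is very rarely empty.
For Gaussian matrices, the chance of this event can be studied through the joint density of the eigenvalues.
No such density is available for general entries.
In this paper, we treat an empty interval as a rare selection outcome and prove a Stein identity under the selected law.
For real Wigner matrices with sub-Gaussian entries, we obtain the small deviation inequality
$\PP(\lambda_{\max}\le 2-\delta)\le C\exp(-cn^2\delta^3)$ for all $0<\delta\le2$.
Throughout the range $n^{-2/3}\ll\delta\ll1$, the inequality holds with the Tracy--Widom constant $c=1/24-o(1)$, which cannot be improved.
The method also gives Gaussian tail bounds for gaps in the bulk and for the upper tail of the least singular value of a square matrix.
\end{abstract}

\section{Introduction}

The eigenvalues of a large random matrix repel one another.
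For Gaussian matrices, an interval that typically holds $L$ eigenvalues is empty with probability of order $\exp(-cL^2)$.
The best known instance is the lower tail of the largest eigenvalue $\lambda_1$.
When the spectrum is scaled to fill $[-2,2]$, it takes the form
\begin{equation}\label{eq:ledoux}
\PP(\lambda_1\le2-\delta)\le C\exp(-cn^2\delta^3),\qquad 0<\delta\le2 .
\end{equation}
Ledoux \cite{Ledoux} put forward \eqref{eq:ledoux}, together with its upper tail companion, as the finite-sample form of the Tracy--Widom law.
For the Gaussian ensembles, both inequalities are theorems \cite{LR}.

Is \eqref{eq:ledoux} true for a symmetric matrix of random signs?
If so, does the Tracy--Widom constant govern the tail far beyond the reach of the limit theorem?
The usual universality arguments have an additive error that is polynomially small in $n$.
They lose sight of the event in \eqref{eq:ledoux} once $n^2\delta^3$ is much larger than $\log n$.

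The same obstacle arises in selective inference, where one conditions on an outcome of vanishing probability.
Panigrahi \cite{Pan} overcomes it by working with a randomized selection rule.
Conditioning then becomes multiplication by a smooth weight, and a leave-one-out Stein bound can be measured \emph{relative} to the probability of selection.
We bring this idea to the spectrum of a random matrix, and answer both questions affirmatively for all sub-Gaussian entries.

\subsection{Notation}
For a matrix $A$, we write $\|A\|$ and $\|A\|_{\HS}$ for the operator and Hilbert--Schmidt norms.
A spectral parameter $z$ lies in the upper half-plane, and $\eta=\im z$.
A prime denotes a derivative and $\top$ a transpose.
The Stieltjes transform of the semicircle law is $\msc(z)$.
The roots of $1+z\zeta+\zeta^2$ are $\msc$ and $1/\msc$. They are at distance $|z^2-4|^{1/2}$, and $|z+\msc|\ge1$.
Positive constants $c,C$ may change from line to line.
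They depend on the sub-Gaussian bound $B$ below and on parameters that have been declared fixed.

\subsection{Organization}
Section \ref{sec:frame} introduces the model, explains the argument for Gaussian entries, and reviews earlier work.
Section \ref{sec:row} reduces calculations under the selected law to a single row.
Section \ref{sec:bulk} treats the bulk and the least singular value, where a coarse form of the method is enough.
Section \ref{sec:edge} treats the largest eigenvalue.
Section \ref{sec:conc} concludes, and the Appendix contains the proofs.

\section{Gaps under randomized selection}\label{sec:frame}

\subsection{The model}
\begin{assumption}\label{as:W}
The matrix $H=(x_{ij}/\sqrt n)$ is $n\times n$, real and symmetric.
The variables $x_{ij}$, $i\le j$, are independent and centered, $\E\exp(x_{ij}^2/B^2)\le2$, and $\E x_{ij}^2=1$ for $i<j$.
\end{assumption}

The entries may be discrete, skewed, and differently distributed.
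Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues, and put
\[
G(z)=(H-z)^{-1},\qquad m(z)=n^{-1}\tr G(z),\qquad Q(z)=1+zm(z)+m(z)^2 .
\]

Given a bounded function $V\ge0$, suppose that we \emph{select} $H$ when an independent standard exponential variable exceeds $V(H)$.
The probability of selection and the selected law are
\[
\cD=\E e^{-V(H)},\qquad \tE[\,\cdot\,]=\cD^{-1}\E[\,\cdot\;e^{-V(H)}].
\]
We use the same formula for $\tE$, and for the associated probability $\tP$, with any bounded $V$.

\subsection{An exact identity for Gaussian entries}
This subsection only motivates what follows.
Let $H$ belong to the Gaussian orthogonal ensemble, and let $V=\tr f(H)$ with $f$ smooth.
Integration by parts gives
\begin{equation}\label{eq:gauss}
\tE Q(z)=\frac2{n^2}\,\tE\sum_j\frac{f'(\lambda_j)}{z-\lambda_j}-\frac1{n^2}\,\tE\tr G(z)^2 .
\end{equation}
Take for $f$ a steep step at a point $E<2$, so that $\cD$ approximates $\PP(\lambda_1\le E)$.
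Then $\tE\sum_j f'(\lambda_j)=\partial_E\log\cD$.
At the midpoint $z=E+u$, $u=(2-E)/2$, the selected matrix has almost no spectrum, so $m(z)$ is almost real.
Hence $Q=(m+z/2)^2+1-z^2/4$ is at least about $u$.
Now \eqref{eq:gauss} suggests $\partial_E\log\cD\gtrsim n^2u^2/2$, and integration gives the exponent $n^2\delta^3/24$.
Our task is to recover \eqref{eq:gauss} for general entries with an error $o(\delta)$, although $\cD$ may be as small as $\exp(-n^2\delta^3)$.

\subsection{Contributions and related developments}
The limit law of $\lambda_1$ is universal \cite{LY}.
Feldheim and Sodin \cite{FS} proved the upper tail companion of \eqref{eq:ledoux} for symmetrically distributed sub-Gaussian entries.
For the lower tail, Erd\H os and Xu \cite{EX} obtained estimates when $n^{2/3}\delta$ is at most a multiple of $(\log n)^{1/3}$.
Beyond that range, rigidity estimates \cite{EYY,CMS} give decay, but not with the exponent $n^2\delta^3$.
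Sharp constants are known for $\beta$-ensembles \cite{DM,BBBK}, where explicit models are available.
To our knowledge, \eqref{eq:ledoux} was open even for random signs.
Theorem \ref{th:edge} proves it, with the sharp constant in the whole moderate deviation range.

For a gap of length $L/n$ in the bulk, Erd\H os, Schlein and Yau \cite{ESY} proved the bound $C\exp(-c\sqrt L)$; see also \cite{CMS}.
For the least singular value $s_n$ of a square matrix, Rudelson and Vershynin \cite{RV08} bounded $\PP(s_n\ge t/\sqrt n)$ by $C(\log t)/t$ plus an exponentially small term.
Nguyen and Vu \cite{NV} improved this to $C\exp(-ct)$; see also \cite{Wei}.
Theorem \ref{th:bulk} gives $C\exp(-cL^2)$ and $C\exp(-ct^2)$.
The opposite tail of $s_n$ is the subject of the Spielman--Teng conjecture, on which see \cite{SSS} and the recent resolutions \cite{HC,Gong}.

Several ingredients come from elsewhere.
From \cite{Pan} we take smooth selection weights, and Stein errors measured relative to the selection probability; no theorem of that paper is used.
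Identity \eqref{eq:gauss} is the classical loop equation, which gives sub-Gaussian local laws for $\beta$-ensembles in \cite{BMP}.
Deriving concentration from a Stein identity under an exponential tilt is in the spirit of \cite{Cha}.
The Schur complement equation for $m$ is standard \cite{ESY}, and our control of $G_{ii}$ through larger values of $\eta$ follows \cite{CMS}.

\section{Dependence on a single row}\label{sec:row}

\subsection{Preliminaries}
Let $H^{(i)}$ be $H$ without its $i$th row and column.
Write $G^{(i)}$ for its resolvent, $m_i=n^{-1}\tr G^{(i)}$, and $x_i=(x_{ij})_{j\ne i}$.
Define
\[
Y_i=z-H_{ii}+n^{-1}x_i^\top G^{(i)}x_i,\qquad Y_i^\circ=\E[Y_i\mid H^{(i)}]=z+m_i,\qquad Z_i=Y_i-Y_i^\circ .
\]
The Schur complement formula gives
\begin{equation}\label{eq:schur}
G_{ii}=-\frac1{Y_i},\qquad \det(z-H)=Y_i\det(z-H^{(i)}),\qquad m=m_i-\frac{Y_i'}{nY_i}.
\end{equation}
We let $m_i^\circ=m_i-(Y_i^\circ)'/(nY_i^\circ)$, which does not depend on the $i$th row.
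Recall the Ward identity $\sum_l|G_{jl}|^2=\im G_{jj}/\eta$.
We also have $|Y_i'|\le\im Y_i/\eta$, and the same for $Y_i^\circ$. Consequently
\begin{equation}\label{eq:rank}
|m-m_i|\le1/(n\eta),\qquad |m_i^\circ-m_i|\le1/(n\eta).
\end{equation}
Finally, $Q$ is the average over $i$ of
\begin{equation}\label{eq:Q}
1+(z+m)G_{ii}=\frac{Y_i-z-m}{Y_i}=\frac{Z_i}{Y_i}+\frac{Y_i'}{nY_i^2}.
\end{equation}

Our only probabilistic input is the Hanson--Wright inequality, in the form proved in \cite{RV13}.
If $x$ has independent, centered, unit-variance coordinates with sub-Gaussian bound $B$, and $A$ is real symmetric, then
\begin{equation}\label{eq:HW}
\log\E\exp(x^\top Ax-\tr A)\le C\|A\|_{\HS}^2\qquad\text{whenever }\|A\|\le c .
\end{equation}

\subsection{Relative bounds}
Under $\tP$, the conditional law $\nu_i$ of the $i$th row given $H^{(i)}$ has a density proportional to $e^{-V}$ with respect to its original law.
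Any part of $V$ that depends only on $H^{(i)}$ cancels from this density.
This is why the small factor $\cD$ never enters our error terms.
We write $\nu_i(\cdot)$ also for expectation under $\nu_i$.

\begin{lemma}[A selected row]\label{le:row}
Let $R$ be the sum of the moduli of at most eight centered complex random variables.
Suppose that each of their real and imaginary parts $W$ satisfies $\log\E e^{tW}\le Ct^2\sigma^2$ for $|t|\le t_0$.
Let $\nu$ have density proportional to $e^{-\Phi}$, where $|\Phi|\le hR$ and $h+1/\sigma\le ct_0$.
Then, for every $p\ge1$ and each $Z$ among the eight variables,
\[
\nu(R^p)^{1/p}\le C_p(\sigma+h\sigma^2),\qquad|\nu(Z)|\le Ch\sigma^2 .
\]
\end{lemma}

The next observation turns a weak statement about $\tP$ into a strong one about $\PP$.

\begin{lemma}[Removing the weight]\label{le:remove}
If $V\le0$ is bounded and $\tP(V<0)\le1/2$, then $\PP(V\le-v)\le2e^{-v}$ for all $v>0$.
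\end{lemma}

\section{Gaps in the bulk and at the hard edge}\label{sec:bulk}

\subsection{Main results}
\begin{theorem}[Gaussian tails for gaps]\label{th:bulk}
\leavevmode
\begin{enumerate}
\item[(a)] Fix $\kappa>0$. Under Assumption \ref{as:W}, for $|E|\le2-\kappa$ and $0<r\le1$,
\[
\PP\big(H\text{ has no eigenvalue in }(E-r,E+r)\big)\le C\exp(-cn^2r^2).
\]
\item[(b)] Let $M$ be a real $n\times n$ matrix with independent, centered, unit-variance entries, each satisfying $\E\exp(M_{ij}^2/B^2)\le2$. Its least singular value obeys
\[
\PP\big(s_n(M)\ge t/\sqrt n\big)\le C\exp(-ct^2)\qquad\text{for all }t\ge0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For identically distributed entries, the probability in (b) tends to $\exp(-t^2/2-t)$ for fixed $t$ \cite{TV}, so the power $t^2$ is optimal.
By (a) and a union bound, all gaps within $[-2+\kappa,2-\kappa]$ are at most $C\sqrt{\log n}/n$, with probability at least $1-1/n$.
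\end{remark}

\subsection{Main tool}
In case (b), we take $E=0$, replace $H$ by $n^{-1/2}\left(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\right)$, and let $m=(2n)^{-1}\tr G$.

\begin{proposition}[Local law at speed $n^2\eta^2$]\label{pr:bulk}
In either case of Theorem \ref{th:bulk}, fix a sufficiently small $\rho>0$. For all $\eta_1>0$,
\[
\PP\Big(|m-\msc|(E+\ii\eta)\ge\rho\text{ for some }\eta\ge\eta_1\Big)\le C\exp(-cn^2\eta_1^2).
\]
\end{proposition}

One row moves $m$ by $O(1/(n\eta))$.
A weight as strong as $\exp(cn^2\eta^2)$ therefore changes the law of that row by a factor of only $\exp(Ccn\eta)$.
For small $c$, inequality \eqref{eq:HW} survives this change, and so does the approximate equation $Q\approx0$.

\section{The lower tail of the largest eigenvalue}\label{sec:edge}

\subsection{Main results}
\begin{theorem}[Small deviations at the soft edge]\label{th:edge}
Let Assumption \ref{as:W} hold. For every $\eps>0$ there are $x_0,\delta_0>0$, depending only on $\eps$ and $B$, such that
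\begin{equation}\label{eq:sharp}
\PP(\lambda_1\le2-\delta)\le\exp\Big(-\Big(\frac1{24}-\eps\Big)n^2\delta^3\Big)
\qquad\text{whenever }x_0n^{-2/3}\le\delta\le\delta_0 .
\end{equation}
Consequently, \eqref{eq:ledoux} holds for all $n$ and all $0<\delta\le2$, with $c$ and $C$ depending only on $B$.
\end{theorem}

\begin{remark}
Suppose that the off-diagonal entries have a common law, and likewise the diagonal entries.
Then $n^{2/3}(\lambda_1-2)$ converges to the Tracy--Widom law \cite{LY}, whose mass to the left of $-x$ is $\exp(-(1+o(1))x^3/24)$ \cite{RRV}.
Thus $1/24$ cannot be increased in \eqref{eq:sharp} for any such entry law.
\end{remark}

\subsection{Main tools}
At the edge, $Q$ is only of order $\delta$, and we must use the cancellation in $\nu_i(Z_i)$.
For $0<\delta\le3$, put
\[
k=n\delta^{3/2},\qquad\sigma^2=\delta/k,\qquad z_*=2+\ii A\delta,\qquad D(\zeta)=|\zeta-\msc(z_*)|/\sqrt{A\delta}.
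\]
We consider a set $\cZ$ of spectral parameters in one of two cases.
\begin{enumerate}
\item[(I)] $A=1$ and $\cZ=\{z_*\}$.
\item[(II)] $A\ge2$ and $\theta\in(0,1/2]$ are fixed, and $\delta$ is sufficiently small. Besides $z_*$, the set $\cZ$ has three points with $|z-2|\le2\delta$ and $\im z\ge\theta\delta$.
\end{enumerate}
Call $H^{(i)}$ \emph{regular} if $D(m_i(z_*))\le0.7$, and define
\[
R_i=\sum_{z\in\cZ}\big(|Z_i(z)|+\delta|Z_i'(z)|\big).
\]
A \emph{cutoff} is a function $\chi:\mathbb C\to\mathbb C$ with $|\chi|\le1$ and Lipschitz constant at most $C/\sqrt\delta$, which vanishes where $D\ge0.6$.
We abbreviate $\chi(m(z_*))$ to $\chi$, and $\chi(m_i^\circ(z_*))$ to $\chi_i^\circ$.

\begin{assumption}\label{as:V}
When $H^{(i)}$ is regular, $V=V_i^\circ+\Phi_i$, where $V_i^\circ$ depends only on $H^{(i)}$ and $|\Phi_i|\le hR_i$.
The ratio $h/k$ is at most a small constant in case (I), and at most a fixed constant in case (II).
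\end{assumption}

\begin{proposition}[Stein identity under selection]\label{pr:stein}
Let Assumptions \ref{as:W} and \ref{as:V} hold, and let $k$ exceed a large constant. For every cutoff and every $z\in\cZ$,
\[
\tE[\chi Q(z)]=\frac1n\sum_i\tE\Big[\chi_i^\circ\,\frac{\nu_i(Z_i(z))}{Y_i^\circ(z)}\Big]+O(\sigma^2+h^2\sigma^4).
\]
When $H^{(i)}$ is regular, $|\nu_i(Z_i(z))|\le Ch\sigma^2$ and $\nu_i(|G_{ii}(z)|^2)\le C$.
\end{proposition}

Case (I) yields a local law whose failure probability can be made smaller than the probability of our gap.

\begin{proposition}[Local law at speed $n^2\eta^3$]\label{pr:edge}
For $0<\eta\le3$,
\[
\PP\big(|m-\msc|(2+\ii\eta)\ge\tfrac12\sqrt\eta\,\big)\le C\exp(-cn^2\eta^3).
\]
\end{proposition}

We now specify the selection rule for a gap.
Fix $K\ge1$, and let $w=\theta\delta$. For $E\in[2-\delta,2]$, put $z_1=E+\ii w$, $z_2=E+2\ii w$, and
\begin{equation}\label{eq:f}
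f_E(\lambda)=\frac{Kk}\pi\big(2\arg(z_1-\lambda)-\arg(z_2-\lambda)\big),
\end{equation}
with arguments in $(0,\pi)$. Then
\begin{equation}\label{eq:fprime}
f_E'(\lambda)=\frac{Kk}\pi\im\Big(\frac2{\lambda-z_1}-\frac1{\lambda-z_2}\Big)
=\frac{6Kkw^3}{\pi\big((\lambda-E)^2+w^2\big)\big((\lambda-E)^2+4w^2\big)}.
\end{equation}
So $f_E$ increases from $0$ to $Kk$, and $f_E(E)=Kk/2$.
Moreover, $f_E'(\lambda)\le2Kkw^3/(\lambda-E)^4$, and $f_E(\lambda)\le Kkw^3/(E-\lambda)^3$ for $\lambda<E$.
For this rule, one side of the Gaussian identity \eqref{eq:gauss} is universal.

\begin{proposition}[Gaussian form of the identity]\label{pr:sharp}
In case (II), let $\cZ=\{z_*,z_1,z_2,z\}$ and $V=\tr f_E(H)$, and let $\chi$ be a cutoff with values in $[0,1]$. Then
\[
\tE[\chi\re Q(z)]\le\frac2{n^2}\,\tE\Big[\chi\sum_jf_E'(\lambda_j)\re\frac1{z-\lambda_j}\Big]+o(\delta).
\]
Here $o(\delta)/\delta\to0$ as $\delta\to0$ and $k\to\infty$ with $A,K,\theta,B$ fixed, uniformly in $E$, $z$ and the entry laws.
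\end{proposition}

Its proof rests on a second Stein argument, which makes \eqref{eq:HW} asymptotically exact.

\begin{lemma}[Quadratic forms]\label{le:quad}
Let $x$ be as in \eqref{eq:HW}, of dimension at most $n$.
If $S$ is real symmetric with zero diagonal and $\|S\|\le a\le c$, then
\[
\big|\log\E\exp(x^\top Sx)-\|S\|_{\HS}^2\big|\le C\big(\sqrt a\,\|S\|_{\HS}^2+ne^{-c/a}\big).
\]
\end{lemma}

\section{Conclusion}\label{sec:conc}
Under a smooth selection rule, a very rare spectral event perturbs each row of a matrix only mildly.
A leave-one-out identity can then be proved directly under the selected law.
This gives the small deviation inequality for the largest eigenvalue with its sharp constant, and Gaussian tail bounds for gaps in the bulk and at the hard edge.

Our results are upper bounds.
We have not proved a lower bound matching \eqref{eq:sharp} for each entry law over the whole range of $\delta$.
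That would require excluding the last few eigenvalues that a smooth rule lets through.
The best constants in Theorem \ref{th:bulk} also remain to be found, and we have considered only real entries.

\appendix
\section*{Proofs and supporting results}

\section{Proofs for Section \ref{sec:row}}

\begin{proof}[Proof of Lemma \ref{le:row}]
The hypothesis gives $\E R\le C\sigma$, and $\E e^{tR}\le C\exp(Ct^2\sigma^2)$ for $0\le t\le ct_0$.
By Jensen's inequality, $\E e^{-\Phi}\ge e^{-Ch\sigma}$.
Take $t=h+1/\sigma$. Since $t\sigma\ge1$,
\[
\nu(e^{tR})\le e^{Ch\sigma}\,\E e^{2tR}\le\exp(Ct^2\sigma^2).
\]
Thus $\nu(R>Ct\sigma^2+y)\le e^{-ty}$ for $y\ge0$, which gives the moment bound.
If $h\sigma\ge1$, the bound on $\nu(Z)$ follows from the case $p=1$.
If $h\sigma\le1$, we use $\E Z=0$ to get
\[
|\nu(Z)|\le C\,|\E[Z(e^{-\Phi}-1)]|\le Ch\,\E[R^2e^{R/\sigma}]\le Ch\sigma^2.\qedhere
\]
\end{proof}

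\begin{proof}[Proof of Lemma \ref{le:remove}]
We have $\cD=\cD\,\tP(V<0)+\PP(V=0)\le\cD/2+1$. So $\cD\le2$, and Markov's inequality applies.
\end{proof}

\section{Proofs for Section \ref{sec:bulk}}

\begin{proof}[Proof of Proposition \ref{pr:bulk}]
In case (b), the quadratic form in $Y_i$ involves only the $n\times n$ diagonal block of $G^{(i)}$ opposite to $i$.
That block has trace $(\tr G^{(i)}-1/z)/2$.
Hence, in both cases, $Y_i^\circ=\E[Y_i\mid H^{(i)}]$ satisfies $|Y_i^\circ-z-m|\le1/(n\eta)$, and $Q$ is the average of $(Y_i-z-m)/Y_i$.

Write $\Delta(y)=|m-\msc|(E+\ii y)$.
Fix $\eta\in[k_0/n,4/\rho]$, where the large constant $k_0$ is chosen below. Let $z=E+\ii\eta$ and
\[
\varphi=\Big(\min\Big\{\Delta(\eta)-\frac\rho2,\ 2\rho-\sup_{y\ge\eta}\Delta(y)\Big\}\Big)_+,\qquad V=-c_1n^2\eta^2\varphi .
\]
Replacing one row changes $\varphi$ by at most $2/(n\eta)$. So the density of $\nu_i$ is at most $\exp(2c_1n\eta)$.

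On $\{\varphi>0\}$ we have $\rho/2\le\Delta(\eta)\le2\rho$.
The two roots of the quadratic are at distance at least $4\rho$ when $\rho$ is small, so $|Q(z)|\ge\rho^2$.
Also, $\{\varphi>0\}$ is contained in the $H^{(i)}$-measurable event
\[
\mathcal R_i=\big\{|Y_i^\circ(z')-z'-\msc(z')|\le3\rho\text{ for all }z'=E+\ii y,\ y\ge\eta\big\}.
\]
On $\mathcal R_i$ we have $|Y_i^\circ(z')|\ge1/2$.
By the Ward identity, the matrix of the quadratic form in $Y_i(z')$ has squared Hilbert--Schmidt norm at most $C/(ny)$. Its operator norm is at most $1/(ny)$.
Hence \eqref{eq:HW} and the sub-Gaussian tail of $H_{ii}$ give
\begin{equation}\label{eq:bulkrow}
\nu_i\big(|Z_i(E+\ii y)|>t\big)\le C\exp(2c_1n\eta-ct^2ny),\qquad 0<t\le\tfrac14,\quad\eta\le y\le4/\rho .
\end{equation}

The function $y|G_{ii}(E+\ii y)|$ is nondecreasing, because $|G_{ii}'|\le|G_{ii}|/y$.
So $|G_{ii}(z)|>4\cdot2^j$ forces $|G_{ii}(E+\ii2^j\eta)|>4$.
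This in turn forces $2^j\eta<1/4$ and $|Z_i(E+\ii2^j\eta)|>1/4$.
For small $c_1$, \eqref{eq:bulkrow} therefore gives $\nu_i(|G_{ii}(z)|^2)\le C$ on $\mathcal R_i$.

On $\mathcal R_i\cap\{|Z_i(z)|\le t\}$, we have $|1+(z+m)G_{ii}|\le4t+4/(n\eta)$.
On the rest of $\mathcal R_i$ we use $|z+m|\le C$ and the Cauchy--Schwarz inequality. Averaging over $i$,
\[
\rho^2\,\tP(\varphi>0)\le4t+\frac4{n\eta}+C\exp(c_1n\eta-ct^2n\eta/2).
\]
Choose $t=\rho^2/16$, then $c_1$ small, then $k_0$ large. This gives $\tP(\varphi>0)\le1/2$.
By Lemma \ref{le:remove},
\begin{equation}\label{eq:onescale}
\PP(\varphi\ge\rho/4)\le2\exp(-cn^2\eta^2).
\end{equation}

We may assume $n\eta_1\ge k_0$, since otherwise the claim follows by enlarging $C$.
On the event in the proposition, let $y^\dagger\ge\eta_1$ be the largest solution of $\Delta(y)=\rho$.
It is at most $2/\rho$, because $\Delta(y)\le2/y$.
Above $y^\dagger$ we have $\im m\le2$, so $\Delta$ is Lipschitz in $\log y$ with an absolute constant.
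For small $c_2$, the first point $\eta=\eta_1(1+c_2)^j$ at or above $y^\dagger$ thus satisfies $\Delta(\eta)\ge3\rho/4$ and $\sup_{y\ge\eta}\Delta(y)\le\rho$.
At that scale $\varphi\ge\rho/4$. Summing \eqref{eq:onescale} over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bulk}]
Suppose that $(E-r,E+r)$ contains no eigenvalue, with $r\le1$. For $0<b\le1$,
\[
\im m(E+\ii br)\le2b\,\im m(E+\ii r).
\]
There is $c_\kappa>0$ with $c_\kappa\le\im\msc(E+\ii y)\le1$ for $0<y\le1$.
Take $\rho<c_\kappa/2$ and $b=c_\kappa/8$.
Then $|m-\msc|<\rho$ cannot hold at both $E+\ii br$ and $E+\ii r$.
Proposition \ref{pr:bulk} with $\eta_1=br$ proves (a).

With $E=0$ and $r=t/n$, the same argument proves (b) for $t\le n$, and monotonicity extends this to $t\le2n$.
For $t>2n$, the event in (b) implies $\|M\|_{\HS}^2\ge t^2$, which has probability at most $\exp(-ct^2)$ by Bernstein's inequality.
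\end{proof}

\section{Proofs for Section \ref{sec:edge}}

\subsection{Supporting results}

\begin{lemma}[Regular minors]\label{le:reg}
Suppose that $H^{(i)}$ is regular and $z\in\cZ$. Then $\im m_i(z)\le C\sqrt\delta$ and $|Y_i^\circ(z)|\ge0.3$.
In case (II), $Y_i^\circ(z)=1+O(\sqrt\delta)$. Furthermore,
\begin{equation}\label{eq:reg}
\frac1{|Y_i(z)|}\le C\Big(1+\frac{R_i^2}\delta\Big),\qquad|m(z)-m_i^\circ(z)|\le\frac{CR_i}{n\delta}.
\end{equation}
Given $H^{(i)}$, the variables defining $R_i$ satisfy the hypothesis of Lemma \ref{le:row} with $t_0=cn\delta$.
\end{lemma}

\begin{proof}
Since $|\msc(z_*)+1|\le C\sqrt\delta$, regularity gives $|m_i(z_*)+1|\le C\sqrt\delta$.
In case (I), $|Y_i^\circ|\ge1-0.7\sqrt\delta$ if $\delta\le1$, and $|Y_i^\circ|\ge\im z_*\ge1$ otherwise.
In case (II), $|\lambda-z_*|\le C|\lambda-z|$ for all real $\lambda$.
The spectral decomposition then bounds both $\im m_i(z)$ and $|m_i(z)-m_i(z_*)|$ by $C\im m_i(z_*)$. The claims on $m_i$ and $Y_i^\circ$ follow.

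If $R_i\le0.15$, then $|Y_i|\ge0.15$ and
\[
\Big|\frac{Y_i'}{Y_i}-\frac{(Y_i^\circ)'}{Y_i^\circ}\Big|\le\frac{|Z_i'|}{|Y_i|}+\Big|\frac{(Y_i^\circ)'}{Y_i^\circ}\Big|\frac{|Z_i|}{|Y_i|}\le\frac{CR_i}\delta .
\]
If $R_i>0.15$, use $|Y_i|\ge\eta$ and \eqref{eq:rank} instead. This proves \eqref{eq:reg}.

Finally, $G^{(i)}/n$ and $\delta(G^{(i)})^2/n$ have operator norm at most $C/(n\delta)$.
Their squared Hilbert--Schmidt norms are at most $C\im m_i/(n\delta)\le C\sigma^2$.
Apply \eqref{eq:HW} to their real and imaginary parts.
The entry $H_{ii}$ is independent and sub-Gaussian with variance proxy $C/n\le C\sigma^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:quad}]
Let $s=\|S\|_{\HS}^2$ and $\Lambda(t)=\log\E\exp(tx^\top Sx)\ge0$.
For $t\in[0,1]$, let $\E_t$ denote expectation under the law tilted by $\exp(tx^\top Sx)$.
By convexity and \eqref{eq:HW}, its relative entropy is $t\Lambda'(t)-\Lambda(t)\le\Lambda(2t)\le Cs$. The entropy inequality gives
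\begin{equation}\label{eq:ent}
\E_tW\le Cs+\log\E e^W
\end{equation}
for the random variables $W$ used below.

Put $y=Sx$, and let $\psi_j$ be the cumulant generating function of $x_j$.
The coordinate $y_j$ does not involve $x_j$.
So, under the tilted law, the conditional mean of $x_j$ given the other coordinates is $\psi_j'(2ty_j)$.
We have $|\psi_j'(u)-u|\le C\min(u^2,|u|)$.
This follows from Taylor's formula for $|u|\le1$, and from convexity and $0\le\psi_j(u)\le Cu^2$ otherwise.
Since $\Lambda'(t)=\sum_j\E_t[x_jy_j]$,
\begin{equation}\label{eq:Lam}
\big|\Lambda'(t)-2t\,\E_t|y|^2\big|\le C\sqrt a\,\E_t|y|^2+C\,\E_t\sum_jy_j^2\mathbf 1_{|y_j|>\sqrt a}.
\end{equation}

Apply \eqref{eq:ent} with $W=\pm(|y|^2-s)/a$, and \eqref{eq:HW} with the matrix $\pm S^2/a$. This gives $|\E_t|y|^2-s|\le Cas$.
Next let $b=c/a^2$ with $c$ small.
For every set $J$ of indices, \eqref{eq:HW} gives $\E\exp(2b\sum_{j\in J}y_j^2)\le e^{|J|}$. Therefore
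\[
\E\exp\Big(b\sum_jy_j^2\mathbf 1_{|y_j|>\sqrt a}\Big)\le\sum_J\E\exp\Big(\sum_{j\in J}(2by_j^2-ba)\Big)\le\big(1+e^{1-c/a}\big)^n .
\]
By \eqref{eq:ent}, the last term of \eqref{eq:Lam} is at most $Ca^2(s+ne^{-c/a})$.
Integrate \eqref{eq:Lam} over $t\in[0,1]$.
\end{proof}

\subsection{Proofs of Propositions \ref{pr:stein}, \ref{pr:edge} and \ref{pr:sharp}}

\begin{proof}[Proof of Proposition \ref{pr:stein}]
By \eqref{eq:rank}, for large $k$ both $\chi$ and $\chi_i^\circ$ vanish unless $H^{(i)}$ is regular. Fix a regular minor.
We have $h+1/\sigma\le cn\delta$ with a small constant $c$, since $n\delta=k/\sqrt\delta$ and $1/\sigma=\sqrt{k/\delta}$.
Lemmas \ref{le:row} and \ref{le:reg} give $|\nu_i(Z_i)|\le Ch\sigma^2$ and
\[
\nu_i(R_i^p)^{1/p}\le C_p\varrho,\qquad\text{where }\varrho=\sigma+h\sigma^2\le C\sqrt\delta .
\]
By \eqref{eq:reg}, every moment of $1/|Y_i|=|G_{ii}|$ under $\nu_i$ is bounded, and $|\chi-\chi_i^\circ|\le CR_i/k$.
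Also $|Y_i'|\le C/\sqrt\delta+R_i/\delta$. From \eqref{eq:Q},
\[
\chi\big(1+(z+m)G_{ii}\big)=\chi_i^\circ\frac{Z_i}{Y_i^\circ}-\chi_i^\circ\frac{Z_i^2}{Y_iY_i^\circ}+(\chi-\chi_i^\circ)\frac{Z_i}{Y_i}+\chi\frac{Y_i'}{nY_i^2}.
\]
By H\"older's inequality, the last three terms have $\nu_i$-expectations of order $\varrho^2$, $\varrho^2/k$ and $1/(n\sqrt\delta)=\sigma^2$.
Take the expectation $\tE$ and average over $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:edge}]
Work in case (I) with $k\ge k_0$, and regard $Q$ as a polynomial in $\zeta=m(z_*)$.
Its roots are at distance at least $2\sqrt\delta$.
Hence $|Q|\ge\delta/2$ on the annulus $0.4\le D\le0.6$, and $\overline Q/|Q|$ has gradient $O(\delta^{-1/2})$ there.

Choose fixed Lipschitz functions $\varphi,\omega$ with values in $[0,1]$ as follows.
The function $\varphi$ equals $1$ on $[0.45,0.55]$ and vanishes outside $[0.42,0.58]$.
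The function $\omega$ equals $1$ on $[0.42,0.58]$ and vanishes outside $[0.4,0.6]$. Set
\[
\chi=\omega(D)\,\overline Q/|Q|,\qquad V=-c_1k^2\varphi(D(m(z_*))).
\]
Let $V_i^\circ$ be $V$ with $m_i^\circ$ in place of $m$.
By \eqref{eq:reg}, Assumption \ref{as:V} holds with $h=Cc_1k$. Proposition \ref{pr:stein} yields
\[
\frac\delta2\,\tP(V<0)\le\tE[\chi Q]\le C\big(c_1\delta+\delta/k+c_1^2\delta^2\big).
\]
For small $c_1$ and large $k_0$, we get $\tP(V<0)\le1/2$.
Write $\Delta(y)=|m-\msc|(2+\ii y)/\sqrt y$. Lemma \ref{le:remove} gives
\begin{equation}\label{eq:annulus}
\PP\big(0.45\le\Delta(\delta)\le0.55\big)\le2\exp(-c_1n^2\delta^3).
\end{equation}

We may assume $n\eta^{3/2}\ge k_0$.
Always $\Delta(3)\le2/(3\sqrt3)<0.4$.
So, if $\Delta(\eta)\ge1/2$, there is a largest $y^\dagger\in[\eta,3]$ with $\Delta(y^\dagger)=1/2$.
On $[y^\dagger,3]$ we have $|m'|\le\im m/y\le C/\sqrt y$, and the same for $\msc$.
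Thus $\Delta$ is Lipschitz in $\log y$ there, with an absolute constant.
For small $c_2$, some point $\delta=\eta(1+c_2)^j\le3$ therefore has $\Delta(\delta)\in[0.45,0.55]$.
Sum \eqref{eq:annulus} over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sharp}]
We write $f=f_E$ and divide the proof into four steps. In Steps 1 and 2, a regular minor $H^{(i)}$ is fixed, and $\E$ refers to the original law of the $i$th row.

\smallskip\noindent\textbf{Step 1.} \emph{The weight on one row.}
By interlacing, $\tr\arg(z_l-H)-\tr\arg(z_l-H^{(i)})$ lies in $(0,\pi)$ for $l=1,2$.
By \eqref{eq:schur}, it equals $\arg Y_i(z_l)$.
Hence $V=V_i^\circ+\Phi_i$, with
\[
\Phi_i=\frac{Kk}\pi\Big(2\big(\arg Y_i-\arg Y_i^\circ\big)(z_1)-\big(\arg Y_i-\arg Y_i^\circ\big)(z_2)\Big).
\]
Since $Y_i^\circ=1+O(\sqrt\delta)$ and arguments are bounded, we have
\[
|\arg Y_i-\arg Y_i^\circ-\im Z_i|\le C\big(\sqrt\delta R_i+\min(R_i^2,R_i)\big).
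\]
So Assumption \ref{as:V} holds with $h=Ck$. With $T=f'(H^{(i)})$, formula \eqref{eq:fprime} gives
\[
\Phi_i=\frac{x_i^\top Tx_i-\tr T}n+\Psi,\qquad|\Psi|\le Ck\big(\sqrt\delta R_i+\min(R_i^2,R_i)\big).
\]

Fix $q>0$, and let $\nu'$ have density proportional to $e^{q|\Psi|}$.
For small $\delta$, Lemma \ref{le:row} applies to $\nu'$ and gives $\nu'(R_i^2)^{1/2}\le C_q(\sqrt{\delta/k}+\delta)$.
By convexity of the cumulant generating function,
\begin{equation}\label{eq:Psi}
\log\E e^{q|\Psi|}\le q\,\nu'(|\Psi|)\le C_q\,k\delta\,(k^{-1/2}+\sqrt\delta).
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The mean of $\re Z_i$.}
For $t\in[0,1]$, define
\[
\Lambda(t)=\log\E\exp\big(tk\re Z_i(z)-\Phi_i\big),\qquad S_t=n^{-1}\big(tk\re G^{(i)}(z)-T\big).
\]
The exponent equals $x_i^\top S_tx_i-\tr S_t-tkH_{ii}-\Psi$.
By Lemma \ref{le:reg} and \eqref{eq:fprime}, $\|S_t\|\le C\sqrt\delta$ and $\|S_t\|_{\HS}^2\le Ck^2\sigma^2=Ck\delta$. Put
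\[
\gamma_i=\sqrt\delta\Big(1+\frac1n\sum_{z'\in\cZ}\sum_{j\ne i}|G^{(i)}_{jj}(z')|^2\Big),\qquad e_i=\gamma_i+k^{-1/2}+\delta^{1/4}.
\]
Since $k^2/n=k\delta^{3/2}$, both $k^2/n$ and $\sum_j(S_t)_{jj}^2$ are at most $Ck\delta\gamma_i$.

Split the exponent as $U+W$, where $U$ is the off-diagonal part of the quadratic form.
Fix $q\ge2$, and let $p$ be its conjugate exponent.
By \eqref{eq:HW} for the diagonal part, the sub-Gaussian bound for $H_{ii}$, \eqref{eq:Psi} and Cauchy--Schwarz,
\[
\log\E e^{bW}\le C_q\,k\delta\,e_i\qquad(|b|\le q).
\]
Lemma \ref{le:quad}, with $a=C\sqrt\delta$, gives
\[
\log\E e^{bU}=b^2\|S_t\|_{\HS}^2+O(k\delta e_i)\qquad(0\le b\le2).
\]
Here we used $ne^{-c/\sqrt\delta}\le Cn\delta^{11/4}=Ck\delta^{5/4}$.
H\"older's inequality gives
\[
p\log\E e^{U/p}-\frac pq\log\E e^{-qW/p}\le\Lambda(t)\le\frac1p\log\E e^{pU}+\frac1q\log\E e^{qW}.
\]
Together these show that
\[
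\big|\Lambda(t)-\|S_t\|_{\HS}^2\big|\le k\delta\,(C/q+C_qe_i).
\]

By Jensen's inequality, $tk\,\nu_i(\re Z_i(z))\le\Lambda(t)-\Lambda(0)$. Also,
\[
\|S_t\|_{\HS}^2-\|S_0\|_{\HS}^2\le-\frac{2tk}{n^2}\tr\big(T\re G^{(i)}(z)\big)+Ct^2k\delta .
\]
Take $t=q^{-1/2}$, and let $g(\lambda)=f'(\lambda)\re(z-\lambda)^{-1}$. We obtain
\begin{equation}\label{eq:mean}
\nu_i(\re Z_i(z))\le\frac2{n^2}\tr g(H^{(i)})+\delta\,(Cq^{-1/2}+C_qe_i).
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{The diagonal entries.}
We have $G^{(i)}_{jj}=G_{jj}-G_{ij}^2/G_{ii}$. By the Ward identity,
\[
\sum_j|G_{ij}^2/G_{ii}|^2\le\Big(\frac{\im G_{ii}}{\eta|G_{ii}|}\Big)^2\le\eta^{-2}.
\]
If $\chi_i^\circ\ne0$, then \eqref{eq:rank} shows that every minor $H^{(j)}$ is regular.
Proposition \ref{pr:stein} thus gives $\tE[\chi_i^\circ|G_{jj}(z')|^2]\le C$ for $z'\in\cZ$. Hence
\[
\tE[\chi_i^\circ\gamma_i]\le C\sqrt\delta\Big(1+\frac1{n\delta^2}\Big)=C\Big(\sqrt\delta+\frac1k\Big),
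\]
and so $\tE[\chi_i^\circ e_i]\to0$.

\smallskip\noindent\textbf{Step 4.} \emph{Restoring the row.}
The function $g$ vanishes at infinity and has total variation at most $Ck/\delta^2$.
By interlacing, $n^{-2}|\tr g(H)-\tr g(H^{(i)})|\le C\delta/k$.
On a regular minor, $n^{-2}|\tr g(H^{(i)})|\le C\delta$, by \eqref{eq:fprime} and Lemma \ref{le:reg}.
Also $|\chi-\chi_i^\circ|\le C/k$, by \eqref{eq:rank}.
Finally, $\nu_i(Z_i)/Y_i^\circ=\nu_i(Z_i)+O(\delta^{3/2})$, and the error term in Proposition \ref{pr:stein} is $O(\delta/k+\delta^2)$.
Substituting \eqref{eq:mean} into that proposition gives
\[
\tE[\chi\re Q(z)]\le\frac2{n^2}\,\tE[\chi\tr g(H)]+Cq^{-1/2}\delta+o(\delta).
\]
Since $q$ is arbitrary, the claim follows.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{th:edge}]
Let $\eps$ be small and let $\cG=\{\lambda_1\le2-\delta\}$.
We prove \eqref{eq:sharp} with $C\eps$ in place of $\eps$.
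In this proof, $C$ depends only on $B$, and $C_\eps$ only on $B$ and $\eps$.
We choose $A$, then $K$, then $\theta\le\eps^3$, and finally take $\delta$ small and $k$ large.
We may assume $\PP(\cG)\ge e^{-k^2/24}$.

\smallskip\noindent\textbf{Step 1.} \emph{The selection probability.}
Let $\chi$ be a cutoff with values in $[0,1]$ that equals $1$ where $D\le1/2$.
By Proposition \ref{pr:edge}, we can fix $A\ge2$, depending only on $B$, so that $\PP(\chi\ne1)\le Ce^{-2k^2}$.
On $\{\chi\ne0\}$ we have $\im m(z_*)\le C\sqrt\delta$, and therefore
\[
\sum_j\frac{\delta^2}{(\lambda_j-2)^2+\delta^2}\le Ck .
\]
It follows that, on this event,
\begin{equation}\label{eq:count}
\sum_{j:\,|\lambda_j-a|\ge b\delta}\frac{\delta^2}{(\lambda_j-a)^2}\le\frac{Ck}{b^2}\qquad\text{for all }a\in[2-\delta,2],\ b\in(0,1].
\end{equation}

Let $E$ range over $I=[2-(1-\eps)\delta,\ 2-\eps\delta]$. Put $V=\tr f_E(H)$ and $\cD(E)=\E e^{-V}\le1$.
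On $\cG\cap\{\chi=1\}$, every eigenvalue is at least $\eps\delta$ below $E$.
By \eqref{eq:count}, $V\le CK\theta^3\eps^{-3}k^2\le\eps k^2$ on this event, provided $\theta$ is small. Thus
\begin{equation}\label{eq:lowerD}
\cD(E)\ge\tfrac12e^{-\eps k^2}\PP(\cG)\ge e^{-k^2}.
\end{equation}
In particular, $\tP(\chi\ne1)\le Ce^{-k^2}\le\eps$.

By Jensen's inequality, $\tE V\le\log\tE e^V=-\log\cD(E)\le k^2$.
Each eigenvalue at or above $E$ contributes at least $Kk/2$ to $V$.
So the number $N$ of these eigenvalues satisfies $\tE N\le2k/K$.

\smallskip\noindent\textbf{Step 2.} \emph{A lower bound on $\re Q$.}
Let $u=(2-E)/2\ge\eps\delta/2$, $\eta=\eps^3\delta$ and $z=E+u+\ii\eta$.
On $\{\chi\ne0\}$, we have $\im m(z)\le C_\eps\sqrt\delta$, by comparison with $z_*$ as in Lemma \ref{le:reg}.
Applying \eqref{eq:count} with $a=E+u$ to the eigenvalues below $E$, we also get
\[
\im m(z)\le\frac N{n\eta}+C\eps\sqrt\delta .
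\]
Combining the two bounds, and taking $K$ large,
\[
\tE[\chi(\im m(z))^2]\le C_\eps\sqrt\delta\,\frac{\tE N}{n\eta}+C\eps^2\delta\le\frac{C_\eps\delta}K+C\eps^2\delta\le C\eps\delta .
\]
Now $Q=(m+z/2)^2+1-z^2/4$ and $\re z=2-u$. Hence
\[
\re Q(z)\ge u-u^2/4-(\im m(z)+\eta/2)^2 ,
\]
and consequently
\begin{equation}\label{eq:lowerQ}
\tE[\chi\re Q(z)]\ge u-C\eps\delta .
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{A differential inequality.}
Since $\partial_Ef_E=-f_E'$ is bounded,
\[
(\log\cD)'(E)=\tE\sum_jf_E'(\lambda_j).
\]
For $\lambda\le E+\eps u$, we have $\re(z-\lambda)^{-1}\le1/((1-\eps)u)$.
For larger $\lambda$, we use $|z-\lambda|\ge\eta$ and $f_E'(\lambda)\le2Kkw^3/(\lambda-E)^4$.
By \eqref{eq:count}, on $\{\chi\ne0\}$ these larger eigenvalues contribute at most $C_\eps K\theta^3\delta$ to
\[
\frac2{n^2}\sum_jf_E'(\lambda_j)\re\frac1{z-\lambda_j}.
\]
This contribution is at most $\eps\delta$ when $\theta$ is small.
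As $f_E'\ge0$, Proposition \ref{pr:sharp} and \eqref{eq:lowerQ} give
\[
u-C\eps\delta\le\frac{2\,(\log\cD)'(E)}{(1-\eps)n^2u},
\qquad\text{and so}\qquad
(\log\cD)'(E)\ge n^2\Big(\frac{(2-E)^2}8-C\eps\delta^2\Big).
\]

Integrate over $I$, and use $\cD\le1$ at its right endpoint.
At the left endpoint, this gives $\cD\le\exp(-(1/24-C\eps)k^2)$.
By \eqref{eq:lowerD},
\[
\PP(\cG)\le2\exp\big(-(1/24-C\eps)k^2\big).
\]
The factor $2$ is absorbed for large $k$. Since $k^2=n^2\delta^3$, this proves \eqref{eq:sharp}.

\smallskip\noindent\textbf{Step 4.} \emph{The remaining values of $\delta$.}
Apply \eqref{eq:sharp} with $\eps=1/48$.
If $\delta<x_0n^{-2/3}$, or if $\delta_0<x_0n^{-2/3}$, then $n^2\delta^3$ is bounded and \eqref{eq:ledoux} holds for large $C$.
Otherwise, for $\delta_0\le\delta\le2$,
\[
\PP(\lambda_1\le2-\delta)\le\exp(-n^2\delta_0^3/48)\le\exp(-cn^2\delta^3).
\]
This completes the proof of \eqref{eq:ledoux}.
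\end{proof}

\end{document}
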